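\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\setlist{noitemsep,topsep=2pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Holant}{\operatorname{Holant}}
\newcommand{\PlHolant}{\operatorname{Pl-Holant}}
\newcommand{\PlCSP}{\operatorname{Pl-\#CSP}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\SP}{\#\mathrm{P}}
\newcommand{\PP}{\mathrm{PP}}
\newcommand{\WPP}{\mathrm{WPP}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Av}{\mathcal{C}}
\newcommand{\Bin}{\mathcal{S}}
\newcommand{\Dg}{\mathcal{D}}
\newcommand{\tp}{\mathsf{T}}

\title{The Complexity of Planar Boolean Holant Problems\\ with Complex Weights}
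\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the planar Holant problems defined by finite sets of Boolean signatures with complex algebraic weights. The signatures need not be symmetric or real, their arities are arbitrary, and no auxiliary signature is assumed. Every such problem is either \#P-hard or computable in polynomial time with an oracle in WPP. A problem of the second kind is low for PP, so it is not \#P-hard unless the counting hierarchy collapses. Earlier planar classifications required symmetry, auxiliary signatures, or a single signature of a special form. The main new tools are an induction on branched double covers that produces a Pfaffian formula, a square root argument on the spin group, and a form of pinning that acts on corners instead of edges.
\end{abstract}

\section{Introduction}

The perfect matchings of a planar graph can be counted in polynomial time by Kasteleyn's algorithm~\cite{Kas67}, although the same task is $\SP$-hard on general graphs~\cite{Val79}. Valiant's holographic algorithms~\cite{Val08} carried this advantage over to many other problems. They prompted a long effort to determine which counting problems with local constraints stop being $\SP$-hard in the plane.

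For Boolean \#CSP, the answer is known. Cai, Lu, and Xia~\cite{CLX10} treated symmetric real constraints, Guo and Williams~\cite{GW} treated symmetric complex constraints, and Cai and Fu~\cite{CF22} removed the symmetry. Holographic algorithms, however, belong to the larger framework of Holant problems, which also contains perfect matchings. There the planar picture has been incomplete. Cai, Fu, Guo, and Williams~\cite{CFGW22} classified symmetric signatures and found a tractable family that matchgates do not explain. For asymmetric signatures, there are classifications of the six-vertex model~\cite{CFS21}, of the eight-vertex model~\cite{CFST26}, and of sets that contain four particular unary signatures~\cite{Bac21}. The two vertex models each revealed further planar algorithms.

Without planarity, the Boolean classification was recently completed by Liu, Meng, and Wang~\cite{LMW26}, following the real case of Shao and Cai~\cite{SC20}. Zhou~\cite{Zho26} has extended it to all finite domains. These proofs permute the inputs of a gadget freely, which cannot be done in the plane. The planar setting also behaves differently. Whistler~\cite{Whi26} showed that, unless $\mathrm{FP}=\SP$, tractability is undecidable for planar Holant problems on three values and for bipartite planar Holant problems on two.

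In this paper, we treat all planar Boolean Holant problems. A \emph{signature} is a function $f\colon\{0,1\}^k\to\mathbb{C}$ with algebraic values. An instance $\Omega$ of $\PlHolant(\F)$ is a plane multigraph in which each vertex $v$ has a signature $f_v\in\F$, whose inputs are the edges at $v$ in counterclockwise order. The task is to compute
\[
 \Holant_\Omega=\sum_{x\colon E\to\{0,1\}}\ \prod_v f_v\bigl(x|_{E(v)}\bigr).
\]
Reflected signatures can be allowed by adding them to $\F$. Our result is the following.

\begin{theorem}\label{thm:intro}
For every finite set $\F$ of Boolean signatures with complex algebraic values, at least one of the following holds:
\begin{enumerate}
\item $\PlHolant(\F)$ is $\SP$-hard;
\item $\PlHolant(\F)$ is computable in polynomial time with an oracle in $\WPP$, and hence is low for $\PP$.
\end{enumerate}
Exactly one holds unless the counting hierarchy collapses to $\PP$.
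\end{theorem}

The second alternative is weaker than membership in FP. We do not prove that the oracle can be removed, or that one can decide which alternative holds. In this respect the theorem resembles the $\mathrm{FP}^{\mathrm{NP}}$ versus $\SP$ dichotomy of Meng, Wang, and Xia~\cite{MWX25}. Our oracle has only one use: it evaluates a sum for which a polynomial-size list of possible values is already known. The rest of each algorithm consists of products, computations on graphs of treewidth two, the known algorithms for Boolean \#CSP, and Kasteleyn's algorithm.

The proof divides according to whether a singular nonzero binary signature is available. If one is, then edges can be pinned, but the pins come in pairs and need not be movable between faces. We avoid moving them by building gadgets only from copies of an instance that has been cut open. In the main case, we show that every such gadget with four unpinned edges satisfies the matchgate identity. The quadratic terms of this identity are weights in a branched double cover of the instance, and an induction on covers expresses the whole instance as a Pfaffian. This does not require the signatures themselves to be matchgates. The recurrence is in the spirit of Kuo's condensation~\cite{Kuo04}.

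If no edge can be pinned, then we study the signatures of arity~4, and find three possibilities. In the first, an instance has only polynomially many possible values. In the second, the value of an instance is the square of a matrix coefficient of a spin representation. Then either $\F$ consists of matchgates, or it computes the square of a hard planar \#CSP. In the third, we can pin the relative state of two consecutive edges, and the induction on covers applies again, now to domain walls.

Several ingredients come from earlier work. We use the dichotomy of~\cite{CF22} and some hardness results from~\cite{GW}, but no dichotomy for Holant problems on general graphs. Pinning after a change of variables follows the example of~\cite{CLX10,GW}. On general graphs, closed orbits were used to describe spans of gadgets in~\cite{CY25,Zho26}. Interpolation of Zariski closures and hardness on covers of a fixed instance also appear in~\cite{Zho26}. The tractable families in Lemma~\ref{lem:manypins} are those of Holant$^*$~\cite{CLX11}.

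Section~\ref{sec:prelim} collects definitions and known results, and Section~\ref{sec:span} removes vanishing signatures. Sections~\ref{sec:wick} and~\ref{sec:pins} treat problems with pins. Section~\ref{sec:four} analyzes signatures of arity~4 when there are no pins. Sections~\ref{sec:sqrt} and~\ref{sec:ties} handle the two cases that remain, and Section~\ref{sec:main} assembles the proof.

\section{Preliminaries}\label{sec:prelim}

\subsection{Problems and Definitions}

Let $K\subset\mathbb{C}$ be the field of algebraic numbers, let $V=K^2$, and let $M_2$ be the algebra of 2-by-2 matrices over $K$. A signature of arity $k$ is a tensor in $V^{\otimes k}$, and we call its inputs \emph{legs}. An edge contracts two legs by the form $u^\tp v$. We write a symmetric signature as the list $[f_0,\dots,f_k]$ of its values by Hamming weight. Reductions are polynomial-time Turing reductions. \emph{Generic} means outside a proper Zariski closed set.

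We call an instance a \emph{grid}. A \emph{term} is an assignment $x$ to its edges, and $w(x)$ is the product of the signature values under $x$. The value of a grid is multiplicative over components. A \emph{corner} is the angle between two consecutive legs at a vertex. When convenient, we subdivide edges so that there are no loops.

A nonzero tensor is \emph{prime} if it is not a tensor product across any proper partition of its legs. Every nonzero tensor is a product of primes, whose legs may interleave.

\begin{lemma}[cf.~\cite{PR92}]\label{lem:prime}
Let $i\ne j$ be legs of a prime tensor $h$. Contracting all other legs with generic vectors gives a nonsingular matrix.
\end{lemma}

\begin{proof}
As a multilinear form, $h=\sum_{a,b}B_{ab}x_ay_b$ is an irreducible polynomial, where the $B_{ab}$ are polynomials in the other vectors. If $\det B=0$ identically, then $B_{ab}=p_aq_b$ by unique factorization, and $h$ is reducible.
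\end{proof}

\subsection{Realization and Interpolation}

A \emph{gate} is a plane network in a disc with dangling edges on the boundary. It may be disconnected and may contain bare wires. A signature of arity $2j$ is an operator on $V^{\otimes j}$, with $j$ consecutive legs as inputs.

\begin{definition}
The set $\Av$ of \emph{available} signatures is the smallest set that contains $\F$, is closed under scalars and gates, and contains with each operator $M$ all $K$-points of the Zariski closure of $\{cM^n: c\in K,\ n\ge1\}$. The set $\Bin\subseteq M_2$ consists of the available binary signatures.
\end{definition}

The set $\Bin$ is closed under products and transposition.

\begin{lemma}\label{lem:avail}
Every member of $\Av$ is a linear combination of $\F$-gates. If $\F'\subset\Av$ is finite, then $\PlHolant(\F')\le_T\PlHolant(\F)$.
\end{lemma}

\begin{proof}
Only the last rule needs an argument. Let $M'$ lie in the closure, and suppose it occurs $N$ times in a grid. The vectors $(M^n)^{\otimes N}$ lie in a symmetric power of dimension $d=N^{O(1)}$. They are successive images under one linear map, so those with $n\le d$ span them all. Their span contains $M'^{\otimes N}$. Linear algebra in the symmetric power therefore expresses the value of the grid through $d$ grids in which $M'$ is replaced by $M^n$. The case $N=1$ gives the first statement.
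\end{proof}

For an operator $M$, let $M^\omega$ be the spectral projection onto the sum of its generalized eigenspaces with nonzero eigenvalue. The \emph{order} of an invertible operator always means its order modulo scalars.

\begin{lemma}\label{lem:interp}
Let $M\in\Av$ be an operator. Then $M^\omega\in\Av$. If $M$ is invertible, then $\Av$ contains the algebraic group generated by $M$ and the scalars. If $M$ has infinite order, then this group contains one of the following.
\begin{enumerate}
\item A subgroup $t^L$, where $L$ is nonscalar and diagonalizable with integer eigenvalues. In this case, $\Av$ contains the projections onto the two extreme eigenspaces of $L$.
\item A subgroup $\exp(tL)$, where $L\ne0$ is nilpotent. In this case, $\Av$ contains the last nonzero power of $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
A closed subsemigroup of an algebraic group is a subgroup. Apply this to the high powers of $M$ on the image of $M^\omega$. A connected commutative linear group is generated by subgroups of the two stated forms. The singular operators are limits of rescaled powers of $2^{\pm L}$ or of $\exp(L)$.
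\end{proof}

We use two classical facts of Burnside and Schur. A torsion subgroup of $\PGL_n$ over a number field is finite. A torsion subgroup of $\PGL_n(\mathbb{C})$ has an abelian subgroup of finite index.

\subsection{Matchgate Signatures}\label{sec:matchgates}

We refer to~\cite{CG14} for the following facts. Matchgate signatures are closed under gates and under negating an input, and a grid of matchgates can be evaluated in polynomial time. Given numbers $a_{ij}=a_{ji}$, the function
\begin{equation}\label{eq:pf}
 \operatorname{Pf}_a(Y)=\sum_{\text{pairings $\mu$ of }Y}(-1)^{\text{crossings of }\mu}\prod_{\{i,j\}\in\mu}a_{ij}
\end{equation}
of a set $Y$ of legs is the signature of an efficiently constructible matchgate. When all $a_{ij}=1$, it is the \emph{parity signature} $[1,0,1,0,\dots]$. The support of~\eqref{eq:pf} is an even $\Delta$-matroid. Hence, in a grid of parity signatures and signatures~\eqref{eq:pf} of bounded arity, one can decide in polynomial time whether a partial assignment extends to a nonzero term~\cite{KKR19}.

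Write a signature with legs $a,b,b',a'$, in cyclic order, as a matrix $g_{ab,a'b'}$. Define
\[
 T(g)_{ab}=g_{ab,ab},\qquad T'(g)_{ab}=g_{ab,\bar a\bar b},\qquad Q(g)=\det T(g)-\det T'(g).
\]
We call $T(g)$ the \emph{table} of $g$. We say that $g$ is \emph{even} if all entries outside $T(g)$ and $T'(g)$ vanish. An even $g$ has a block $A$ on $\{00,11\}$ and a block $B$ on $\{01,10\}$, and $Q(g)=\det A-\det B$. Every matchgate signature of arity~4 satisfies $Q(g)=0$.

\subsection{Some Known Dichotomies}

\begin{theorem}[\cite{CF22}]\label{thm:CF}
Let $\mathcal G$ be a finite set of Boolean signatures. Then $\PlCSP(\mathcal G)$ is in $\mathrm{FP}$ if all members of $\mathcal G$ are affine, all are of product type, or all are Hadamard transforms of matchgate signatures. Otherwise it is $\SP$-hard.
\end{theorem}

\begin{theorem}\label{thm:hard}
The following problems are $\SP$-hard.
\begin{enumerate}[label=\textup{(H\arabic*)}]
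\item $\PlCSP([f_0,f_1,f_2])$, unless $f_1=0$, or $f_0f_2=f_1^2$, or $f_0=f_2$, or both $f_0f_2=-f_1^2$ and $f_0=-f_2$.
\item The planar bipartite Holant problem with all parity signatures on one side and $\{h,[1,0,2]\}$ on the other, where $h$ is not a matchgate signature.
\item $\PlHolant([1,1,0,0])$ and $\PlHolant(\{[1,0,0,1],[2,1,1]\})$.
\item $\PlHolant(f)$, where $f=[x_1=x_2][x_3=x_4]+[x_1=x_4][x_2=x_3]$.
\end{enumerate}
\end{theorem}

Statement (H2) is Theorem~\ref{thm:CF} in the Hadamard basis. Statements (H1) and (H3) follow from the dichotomies quoted in Section~2 of~\cite{GW}. The signature in (H4) is called $\hat f$ in Section~3 of~\cite{GW}, where it is shown to compute the planar Tutte polynomial at $(3,3)$. That evaluation is hard by~\cite{Ver05}.

\subsection{The Class WPP}

A language $A$ is in $\WPP$ if there are $g\in\mathrm{GapP}$ and a nowhere zero $h\in\mathrm{FP}$ such that $g=h$ on $A$ and $g=0$ off $A$~\cite{FFK94}. The class is closed under disjoint union. It is contained in AWPP, so $\PP^A=\PP$ for every $A\in\WPP$~\cite{Fen03}. We call a function \emph{low} if it lies in $\mathrm{FP}^A$ for some $A\in\WPP$.

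\begin{lemma}\label{lem:list}
Let $z(\Omega)$ be a sum, over strings of polynomial length, of polynomial-time computable elements of a fixed number field with a polynomial-time computable common denominator. If a list containing $z(\Omega)$ can be computed in polynomial time, then $z$ is low.
\end{lemma}

\begin{proof}
After clearing denominators, each coordinate $\zeta$ of $z$ is a GapP function with a list of distinct integer candidates. For a candidate $a$, the product $\prod_{b\ne a}(\zeta-b)$ over the other candidates is in GapP. It equals $\prod_{b\ne a}(a-b)$ if $\zeta=a$, and 0 otherwise.
\end{proof}

We say that $z$ has \emph{few values} if each nonzero value on an input of size $n$ is a product of $O(n)$ numbers from a fixed finite set. There are only polynomially many such products, so Lemma~\ref{lem:list} applies.

\section{Removing Vanishing Signatures}\label{sec:span}

In the basis $(1,\pm i)/\sqrt2$, an edge is a binary disequality, so its state is an arrow. We call this the \emph{arrow basis}. The \emph{charge} of an input is its number of incoming arrows minus its number of outgoing arrows. The charges in any term sum to zero. Thus, if all nonzero entries in $\F$ have nonnegative charge, or all have nonpositive charge, then we can delete the entries of nonzero charge without changing the value of any grid. After this step, $\F$ is \emph{balanced}: either all its charges are zero, or both signs occur.

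\medskip
\noindent\emph{From here through Section~\ref{sec:ties}, we assume that $\F$ is balanced and that $\PlHolant(\F)$ is not $\SP$-hard. Our goal is to show that it is low.}
\medskip

Use the edge form to regard a signature of arity $2m$ as an element of $(V\otimes V^*)^{\otimes m}=M_2^{\otimes m}$. The group $\PGL_2(K)$ acts on this space by conjugation.

\begin{lemma}\label{lem:span}
There is a reductive group $H\le\PGL_2(K)$ such that, for every $m$, the available signatures of arity $2m$ span the $H$-invariant subspace of $M_2^{\otimes m}$.
\end{lemma}

\begin{proof}
Let $\mathcal X$ be a finite set of available signatures of even arity that contains $f\otimes f$ for each $f\in\F$. Let $g\in\PGL_2$ act on pairs of tensors by $g(f,f')=(gf,g^{-\tp}f')$, and let $\theta$ exchange the two members of a pair. Consider the tuple $x=((f,f))_{f\in\mathcal X}$. The second member of each pair is $f$ with the roles of $V$ and $V^*$ exchanged. Choose $\mathcal X$ so that the stabilizer $H$ of $x$ in $\PGL_2$ is minimal. Then $H$ fixes every available signature of even arity.

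Luna's criterion~\cite{Lun75} says that a point fixed by a reductive subgroup has a closed orbit if and only if its orbit under the normalizer of that subgroup is closed. Apply it to $\langle\theta\rangle$ in $\PGL_2\rtimes\langle\theta\rangle$. The identity component of the normalizer is the image of $\mathrm{SO}_2$, whose weights are the charges. Its orbit is closed because $\F$ is balanced. Hence the $\PGL_2$-orbit of $x$ is closed, and $H$ is reductive by Matsushima's criterion~\cite{PV94}.

An $H$-invariant tensor $y$ defines an equivariant map $gx\mapsto gy$ on this orbit. The map extends to a polynomial map on the ambient space, and averaging makes the extension equivariant. After polarization, $y$ is therefore obtained from tensor products of components of $x$ by invariant contractions. Place these components and the output side by side, so that $V$ and $V^*$ alternate along a line. Since $\dim V=2$, the invariant contractions are spanned by the noncrossing pairings. Each such pairing is a gate.
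\end{proof}

\begin{corollary}\label{cor:span}
Gluing along all legs is a nondegenerate pairing on the span of the available signatures of any even arity. Every nonzero available signature occurs in a grid over $\Av$ of nonzero value. The span of $\Bin$ is $KI$, or $M_2$, or the algebra $\Dg$ of diagonal matrices in some basis.
\end{corollary}

\begin{proof}
The first and last statements follow from complete reducibility. For the second, apply the first to $f\otimes f$.
\end{proof}

\section{Pfaffians from Double Covers}\label{sec:wick}

In this section, we assume that $V$ has a basis with three properties:
\begin{itemize}
\item an edge is a binary equality or a binary disequality;
\item $\Bin$ contains all diagonal matrices, including the coordinate projections $P_0$ and $P_1$;
\item every matrix in $\Bin$ is \emph{monomial}, that is, it has at most one nonzero entry in each row and column.
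\end{itemize}
Terms refer to this basis. Thus each edge has two states, which we can weight or pin.

\subsection{Couplers}

\begin{definition}
A matrix $g_{ab,a'b'}$ is a \emph{coupler} if there is an available operator on $j+2$ parallel wires, for some $j\ge0$, that acts as $g$ on the two outer wires and as $P_0$ or $P_1$ on each middle wire. A 2-by-2 table is \emph{interacting} if it is nonsingular and has at least three nonzero entries.
\end{definition}

Even couplers are closed under four operations.
\begin{enumerate}[label=(C\arabic*)]
\item Multiply a leg by a diagonal matrix.
\item Take a power $g^n$.
\item Rotate $g$ by a half turn. The result $g^\pi$ has the transposed table.
\item Place $g$ to the left of $h$, and close the two adjacent outer wires into one loop that carries a diagonal weight $\Lambda$. We denote the result by $g\circ_\Lambda h$.
\end{enumerate}
After a suitable naming of states, $T(g\circ_\Lambda h)=T(g)\Lambda T(h)$ and $T'(g\circ_\Lambda h)=T'(g)\Lambda'T'(h)$, where $\Lambda'$ is diagonal and $\det\Lambda'=\det\Lambda$. We write $g\circ h$ when $\Lambda$ is generic. If $T(g)$ is interacting, then $T(g\circ g^\pi)$ is symmetric and nonsingular and has no zero entry.

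\begin{lemma}\label{lem:diagonal}
No diagonal coupler has an interacting table.
\end{lemma}

\begin{proof}
Suppose $g$ does. The middle wires of $g\circ g^\pi$ cancel in nested pairs, above and below. We obtain an available diagonal operator on two wires with a nonsingular symmetric table $[f_0,f_1,f_2]$ and $f_0f_1f_2\ne0$. Weighting both wires makes $f_0\ne\pm f_2$. Given a plane graph, replace each vertex by a closed wire and each edge by this operator. This gives a reduction from (H1).
\end{proof}

\begin{lemma}\label{lem:Q}
If some even coupler has an interacting table, then $Q(h)=0$ for every even coupler $h$ with $T(h)\ne0$.
\end{lemma}

\begin{proof}
Let $g$ be an even coupler whose table is nonsingular and has no zero entry, and suppose $Q(h)\ne0$. Put $k=g$ if $Q(g)\ne0$, and $k=g\circ h\circ g$ otherwise. In both cases, $Q(k)\ne0$ and $T(k)$ has no zero entry. So the blocks $A$ and $B$ of $k$ have nonzero diagonal entries, and $\det A\ne\det B$.

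Multiplying $k$ by $\diag(s,s^{-1})\otimes\diag(t,t^{-1})$ preserves both determinants. It gives $\tr A$ and $\tr B$ any two prescribed values, since $st$ and $s/t$ can be chosen independently. If $\det A\ne-\det B$, make both traces zero and consider $k^2$. Its blocks are $-(\det A)I$ and $-(\det B)I$. If $\det A=-\det B$, arrange $(\tr A)^2=\det A$ and $(\tr B)^2=\det B$, and consider $k^3$. Its blocks are $-(\tr A)^3I$ and $-(\tr B)^3I$.

In either case, we have a diagonal coupler $d$ with table $\left[\begin{smallmatrix}\alpha&\beta\\\beta&\alpha\end{smallmatrix}\right]$ and $\alpha^2\ne\beta^2$. Then $d\circ g$ is diagonal with an interacting table, contrary to Lemma~\ref{lem:diagonal}.
\end{proof}

This proof used only (C1)--(C4) and Lemma~\ref{lem:diagonal}. We use it again in Section~\ref{sec:ties}.

\begin{lemma}\label{lem:even}
A coupler $h$ with $\det T(h)\ne0$ or $\det T'(h)\ne0$ is even.
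\end{lemma}

\begin{proof}
Suppose $T(h)$ has no zero row or column. Pin one outer wire, and close it and the middle wires into loops. The resulting matrix in $\Bin$ has a nonzero diagonal entry, so it is diagonal. As this holds for both wires and both pins, $h$ is even.

Now suppose $\det T'(h)\ne0$. Then $h_{y,\bar y}h_{\bar y,y}\ne0$ for some $y\in\{0,1\}^2$. Let $\Lambda$ be a generic tensor product of two diagonal matrices. There is no cancellation in $h\Lambda h$, so its table is nonzero at $y$ and $\bar y$, and it is even by the first paragraph. An entry of $h$ that changes parity has $y$ or $\bar y$ as its row or column. If it were nonzero, it would give a parity-changing entry of $h\Lambda h$.
\end{proof}

\subsection{The Induction on Covers}

Let $x$ be a nonzero term of a grid. For a set $D$ of edges, let $w(D)$ be the weight of the term obtained from $x$ by changing the states on $D$, divided by $w(x)$. Then $w(D)=\prod_v\rho_v(D_v)$, where $D_v$ is the set of edges of $D$ at $v$ and $\rho_v(\emptyset)=1$. Let $\tilde\rho_v$ be the signature~\eqref{eq:pf} with $a_{ij}=\rho_v(\{i,j\})$, and put $\tilde w(D)=\prod_v\tilde\rho_v(D_v)$.

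\begin{lemma}\label{lem:wick}
If some coupler has an interacting table, then $w(D)=\tilde w(D)$ for every grid, every nonzero term $x$, and every $D$.
\end{lemma}

\begin{proof}
We use induction on $\Phi(D)=\sum_v|D_v|^2$, over all loopless grids at once.

Suppose $D$ has a bridge $e$. One side of it contains a vertex of odd degree, so $\tilde w(D)=0$. Cut $e$ and put generic weights on the other edges. The term $x$ gives a nonzero diagonal entry of the resulting matrix in $\Bin$. If $w(D)\ne0$, then changing only one side of the bridge gives a nonzero off-diagonal entry. This is impossible, so $w(D)=0$.

Assume $D$ is bridgeless. If all its degrees are at most~2, the claim holds by definition. Otherwise let $v$ have degree at least~3. There are edges $a,b$, consecutive in $D_v$, such that $\{a,b\}$ is not an edge cut of $D$. Indeed, if $a,b,c$ were consecutive and both $\{a,b\}$ and $\{b,c\}$ were cuts, then a cycle through $a$ would contain three edges at $v$.

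Pin the edges outside $D$ to their states in $x$. Give the changed state of each $e\in D-\{a,b\}$ a weight $t_e$. Near $v$, cut $a$, $b$, and the pinned edges between them. This gives a coupler $g(t)$, in which we name the states of $x$ by~0. For generic $t$, we have $g_{00,00}\ne0$. Lemmas~\ref{lem:Q} and~\ref{lem:even} then give the polynomial identity
\begin{equation}\label{eq:Q}
 g_{00,00}\,g_{11,11}-g_{01,01}\,g_{10,10}=g_{00,11}\,g_{11,00}-g_{01,10}\,g_{10,01}.
\end{equation}
The same identity holds for the signatures $\tilde\rho_v$, because they are matchgate signatures. Take the coefficient of $\prod_et_e$. It is a sum over partitions $D-\{a,b\}=D_1\sqcup D_2$.

The left side contributes
\[
 w(D_1)\,w(D_2\cup\{a,b\})-w(D_1\cup\{b\})\,w(D_2\cup\{a\}).
\]
The first product equals $w(D)$ when $D_1=\emptyset$. All other products involve only proper subsets of $D$.

Each product on the right side has the form $w(D')$ in the grid obtained by gluing two copies of the cut grid to each other. This grid is the double cover branched at the two ends of the cut, so it is planar, and $x$ lifts to it. The set $D'$ consists of $D_1$ in the first sheet, $D_2$ in the second, and one lift of each of $a$ and $b$. Thus the edges of $D$ at each vertex are divided between its two lifts. Some vertex must be divided nontrivially. Otherwise the two sheets would partition the vertices of $D$, with edge cut exactly $\{a,b\}$. Hence $\Phi(D')<\Phi(D)$.

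So $w(D)$ and $\tilde w(D)$ are given by the same expression in quantities that agree by induction.
\end{proof}

\begin{theorem}\label{thm:twopins}
Under the assumptions of this section, $\PlHolant(\F)$ is low.
\end{theorem}

\begin{proof}
Suppose some coupler has an interacting table. Given a nonzero term, Lemma~\ref{lem:wick} converts the grid into a grid of matchgates. By Section~\ref{sec:matchgates}, we can then evaluate the grid and test whether the given term is the lexicographically first nonzero one. The number of terms that pass this test and extend a given partial assignment is 0 or~1. Lemma~\ref{lem:list} therefore lets us find a nonzero term, or learn that there is none.

Suppose no coupler has an interacting table. Regard $w$ as a tensor with one leg for each edge. We claim that, if $w\ne0$, each prime factor $h$ of $w$ has at most two nonzero entries. Pin the edges outside $h$ to their states in a nonzero term. Since $h$ is prime, its edges form a connected subgraph. If $h$ has three nonzero entries, then there are edges $a,b$ of $h$, consecutive among its edges at some vertex, such that $x_a\oplus x_b$ is not constant on its support. Cut them as above, with generic weights on the other edges of $h$. The table of this coupler is nonsingular by Lemma~\ref{lem:prime} and is not monomial. So it is interacting, a contradiction.

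Consequently, the number of nonzero terms extending any partial assignment is zero or a power of two. By Lemma~\ref{lem:list}, we can find a nonzero term $x$ if there is one. By fixing pairs of edges, we can also find the edge sets $D_1,\dots,D_m$ of the prime factors with two nonzero entries. The value of the grid is $w(x)\prod_j(1+w(D_j))$.
\end{proof}

\section{Problems with Pins}\label{sec:pins}

A \emph{pin} is a nonzero vector $u$, taken up to a scalar, such that $uv^\tp\in\Bin$ for some $v\ne0$. A member of $\Bin$ maps each pin to a pin or to zero. A pin need not be available as a unary signature.

\begin{lemma}\label{lem:manypins}
If there are infinitely many pins, then $\PlHolant(\F)$ is in $\mathrm{FP}$.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:span}, $\Bin$ spans $M_2$. Products $(ua^\tp)B(bv^\tp)$ with $B\in\Bin$ show that $uv^\tp\in\Bin$ for all pins $u,v$. If every prime factor of a member of $\F$ has arity at most~2, then a grid splits into paths and cycles. So assume that some prime factor $h$ has arity at least~3.

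Choose two legs of a member of $\F$ and contract the other legs with pins. Let $G\le\PGL_2$ be generated by all nonsingular matrices obtained in this way, and let $\overline G$ be its closure. This group is closed under transposition. It is infinite, because the generic matrix obtained from two legs of $h$ is nonsingular by Lemma~\ref{lem:prime}, and is not constant up to scalars since $h$ is prime. There are three cases.

Suppose the identity component of $\overline G$ is a torus. In its eigenbasis, the edge form is monomial, since the torus is closed under transposition. All members of $G$ are monomial as well. By Lemma~\ref{lem:prime}, $x_i\oplus x_j$ is constant on the support of each prime factor, for any two of its legs. After we split signatures into primes, each component of a grid has at most two nonzero terms, which are easily found.

Suppose the identity component fixes exactly one line $Ku$. Then $G$ fixes this line, and closure under transposition gives $u^\tp u=0$. Hence $u^\tp Bu=0$ for all $B\in G$, so a prime factor vanishes when $u$ is applied to two of its legs. In the arrow basis, every edge applies $u$ to one of its ends. After we split signatures into primes, a component of nonzero value has no more edges than vertices. It thus has treewidth at most~2 and is easily evaluated.

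Finally, suppose $\overline G=\PGL_2$. We derive hardness. If $\F$ has a nonzero signature of odd arity, then pinning its legs in adjacent pairs gives a nonzero unary signature. From it we get every pin singly, so $G$ is available. Otherwise call a generator \emph{odd} if an odd number of legs lie between the two chosen legs. The other generators are available. An odd generator is realized with one leftover leg on each side of the wire, and when two occur on one wire, their leftover legs can be pinned in pairs. So in both cases a subgroup of $G$ of index at most~2 is available. It is dense, and so has an element of infinite order. By Lemma~\ref{lem:interp}, $\Bin$ contains a nontrivial connected subgroup. The available conjugates of this subgroup generate a closed normal subgroup of $\PGL_2$. Hence all binary signatures are available.

All unary signatures may now be used. This is clear if one is available. Otherwise all arities are even, so a grid contains an even number of unary signatures. Two legs of $h$ give an odd generator. Cancelling its matrix and applying rank-one matrices to the leftover legs gives a bare wire with an arbitrary unary signature on each side. This gadget moves a unary signature across an edge. We move them all into one face and pair them.

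By Lemma~\ref{lem:prime}, generic unary signatures reduce $h$ to a prime ternary signature. Up to invertible matrices on its legs, it is $[1,0,0,1]$ or $[1,1,0,0]$~\cite{DVC00}. This contradicts (H3).
\end{proof}

\begin{theorem}\label{thm:pins}
If there is a pin, then $\PlHolant(\F)$ is low.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:manypins}, we may assume that there are finitely many pins.

Suppose $\Bin$ has an invertible element of infinite order, and apply Lemma~\ref{lem:interp}. In the unipotent case, the image of $L$ is the only pin. Then $\Bin$ is triangular and contains $L$, contrary to Corollary~\ref{cor:span}. In the other case, the pins are the two eigenlines of $L$, and $\Bin$ contains all diagonal matrices in the eigenbasis. The images of $P_0^\tp$ and $P_1^\tp$ are pins, so the edge form is monomial. Every $B\in\Bin$ and its transpose map pins to pins or zero, so $B$ is monomial. After rescaling the basis, Theorem~\ref{thm:twopins} applies.

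Otherwise, every invertible element has finite order. By Corollary~\ref{cor:span}, there is a rank-one $P\in\Bin$ with $\tr P\ne0$. Fix a number field containing the entries of $\F$ and $P$. Over this field, $\Bin$ is finite up to scalars, and we fix representatives.

Take a grid of nonzero value and cut an edge. This gives a matrix $cB$, where $B$ is a representative and $\tr B\ne0$. Insert $B$ on the edge if $B$ is singular, and $B^{-1}P$ otherwise. The value is multiplied by a nonzero number from a fixed finite set. When every edge has been treated, all edges carry rank-one matrices from a finite set, so the value is a product of constants, one for each vertex or closed wire. Thus the problem has few values.
\end{proof}

\section{Signatures of Arity 4 without Pins}\label{sec:four}

From here through Section~\ref{sec:ties}, we assume that there is no pin.

\begin{lemma}\label{lem:rigid}
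Every nonzero member of $\Bin$ is invertible and has finite order. No nonzero available signature has a unary tensor factor. A family of members of $\Bin$ that is parametrized by an irreducible variety is constant up to scalars.
\end{lemma}

\begin{proof}
The first statement follows from Lemma~\ref{lem:interp}. For the second, place the signature in a grid of nonzero value and cut the edge at the unary factor. This would give a pin. For the third, fix a nonzero $B(t_0)$ and consider $B(t_0)^{-1}B(t)$. Its invariant $\tr^2/\det$ is a rational function with values in the real interval $[0,4]$, so it is the constant~4. A matrix of finite order with this invariant is scalar.
\end{proof}

A \emph{tie} is one of two projections on a pair of consecutive wires. The tie $p_0$ forces their arrows to be antiparallel, and $p_1$ forces them to be parallel.

\begin{lemma}\label{lem:odd}
If a nonzero signature of odd arity is available, then $p_0$ and $p_1$ are available in the arrow basis.
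\end{lemma}

\begin{proof}
Let $f$ be such a signature of least arity $k$. Then $k\ge3$, and joining any two consecutive legs gives zero. In the arrow basis, this means that exchanging two unequal consecutive inputs negates $f$. The exchanges of positions $j$ and $j+1$ give $f(y)=c_{|y|}(-1)^{\sum_jjy_j}$. The exchange of positions $k$ and $1$ preserves this sign, because $k$ is odd. Hence $c_j=0$ for $0<j<k$. Both $c_0$ and $c_k$ are nonzero by Lemma~\ref{lem:rigid}. Two copies of $f$ joined along $k-2$ legs give a multiple of $p_1$. Rotating $p_1$ by one leg and squaring gives $p_0$.
\end{proof}

For the rest of this section and the next, assume that all arities are even. Color the faces of a grid or gate black and white, and orient each edge with black on its left. Then each edge contracts $V$ with $V^*$, so we may use any basis of $V$. We draw state~0 as an arrow along the orientation and state~1 as an arrow against it.

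The two legs at a corner form a copy of $M_2$, with the bilinear form $\tr(ab)$. A signature $E=\sum_jx_j\otimes y_j$ of arity~4 acts across its corners of one color, and across those of the other color, by
\[
 E(a)=\sum_jx_j\tr(y_ja)\qquad\text{and}\qquad E^r(a)=\sum_jx_jay_j,
\]
respectively. In these two sections, \emph{operator} means such a map. The available operators of one color are closed under composition, under the adjoint $E^*=\sum_jy_j\otimes x_j$, and under multiplying a leg by a member of $\Bin$. They map $\Bin$ into $\Bin$. Since $\Av$ is closed under rotation, the two colors play the same role. In a given basis, $p_0$ is the orthogonal projection onto $\Dg$, and $p_1$ is the projection onto the off-diagonal matrices $\Dg^\perp$.

Let $I,X,Y,Z$ be the Pauli matrices. Write $\langle c\rangle=\langle c_I,c_X,c_Y,c_Z\rangle$ for the operator $\frac12\sum_\sigma c_\sigma\,\sigma\otimes\sigma$, which multiplies $\sigma$ by $c_\sigma$. Then
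\begin{equation}\label{eq:fourier}
 \langle c\rangle^r=\tfrac12\langle\hat c\rangle,\qquad \hat c_\tau=\sum_\sigma\pm c_\sigma,
\end{equation}
where the sign is positive when $\sigma$ and $\tau$ commute. In particular, $p_0=\langle1,0,0,1\rangle$ and $p_1=\langle0,1,1,0\rangle$ satisfy $p_0^r=p_0$ and $(p_1^r)^2=p_0$. So either tie, in either color, gives $p_0$ in both colors.

\begin{lemma}\label{lem:rank23}
If an available operator has exactly two or three nonzero eigenvalues, counted with multiplicity, then $p_0$ is available in some basis.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:interp}, we have an available idempotent $p$ of rank 2 or~3.

\emph{Rank 2.} It suffices to show that the images of $p$ and $p^*$ have the forms $\gamma\Dg$ and $\gamma'\Dg'$, where $\gamma,\gamma'\in\Bin$ and $\Dg,\Dg'$ are the diagonal algebras of two bases. Indeed, removing $\gamma$ and $\gamma'$ gives a nondegenerate $E\in\Dg\otimes\Dg'$, and then $(EE^*)^\omega=p_0$. We go through the cases of Corollary~\ref{cor:span}.

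If $\Bin$ spans $M_2$, then the image of $p$ is spanned by two members $\gamma,\gamma_1$ of $\Bin$. The matrix $\gamma^{-1}\gamma_1$ has finite order, so it is diagonalizable. The same holds for $p^*$, as required.

If $\Bin$ spans $KI$, then $H$ has no invariants in $\Lambda^2M_2\cong\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. Thus $p$ is self-adjoint, and it preserves $KI$ and $\mathfrak{sl}_2$. Every orthogonal basis of $\mathfrak{sl}_2$ is conjugate to $X,Y,Z$ up to scalars. Hence $p$ is a tie in some basis.

If $\Bin$ spans $\Dg$, then $H$ is a nontrivial diagonal group, so $p$ preserves $\Dg$ and $\Dg^\perp$. Either $p$ is a tie, or $p=x\otimes y+x'\otimes y'$ with $x,y\in\Bin$, $x',y'\in\Dg^\perp$, and $\tr(xy)=\tr(x'y')=1$. The two entries of $xy$ have equal modulus, so both have real part $\frac12$. If $x'$ or $y'$ were singular, then $x'y'$ would be $\diag(1,0)$ or $\diag(0,1)$. The entries of $p^r(I)=xy+x'y'\in\Bin$ would then have different moduli. So $x^{-1}x'$ and $y^{-1}y'$ are invertible and off-diagonal. They are therefore diagonalizable, as required.

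\emph{Rank 3.} Write $p=\id-x\otimes y$, and put $m=yx$, so that $\tr m=1$. Then $p^r(a)=\tr(a)I-xay$, and $(p^r)^*(I)=2I-m$ lies in $\Bin$. Hence $m=\diag(\lambda,1-\lambda)$ in some basis, and $\Re\lambda=\frac12$. Put $\delta=\lambda(1-\lambda)=|\lambda|^2\ge\frac14$. The operator $N=(p^r)^*p^r$ is
\[
 N(a)=\bigl(2\tr a-\tr(ma)\bigr)I-\tr(a)\,m+mam.
\]
It acts on $\Dg^\perp$ as the scalar $\delta$. It acts on $\Dg$ as the square of $M=\left[\begin{smallmatrix}1-\lambda&1\\1&\lambda\end{smallmatrix}\right]$, whose eigenvalues are $\frac12\pm\sqrt{5/4-\delta}$.
\begin{itemize}
\item If $\delta=\frac14$, then $N=\frac14\id+I\otimes I$. Interpolation gives $\id+I\otimes I$, contrary to (H4).
\item If $\frac14<\delta\le\frac54$ and $\delta\ne1$, then $M$ is invertible of infinite order, and $(1,1)$ is not an eigenvector. The closure of the powers of $N$ then moves $I$ in a nonconstant family, contrary to Lemma~\ref{lem:rigid}.
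\item If $\delta>\frac54$, then both eigenvalues of $M^2$ have modulus $\delta-1$. So $N^n/\delta^n$ tends to $p_1$.
\item If $\delta=1$, then $\lambda^3=-1$ and $M$ is a multiple of $vv^\tp$ with $v=(1,\lambda)^\tp$. Thus $N(I)$ is a nonzero multiple of $\gamma=\diag(1,\lambda)$. Since $v^\tp\gamma v=0$, the operator $a\mapsto N(\gamma N(a))$ vanishes on $\Dg$. It is invertible on $\Dg^\perp$, so its idempotent is $p_1$.\qedhere
\end{itemize}
\end{proof}

We are left with the following condition:
\begin{equation}\label{eq:014}
 \text{every available operator has 0, 1, or 4 nonzero eigenvalues.}
\end{equation}

\begin{lemma}\label{lem:finite}
If~\eqref{eq:014} holds and every invertible available operator has finite order, then $\PlHolant(\F)$ has few values.
\end{lemma}

\begin{proof}
Work over a number field containing the entries of $\F$. Up to scalars, there are finitely many invertible available operators of each color. If $x\otimes y\ne0$ is available, then $x$ and $y$ are invertible by Lemma~\ref{lem:rigid}, so $(x\otimes y)^r$ is invertible. Hence there are also finitely many operators of rank one. The matrices $x,y$ that occur in black operators of rank one form a finite group modulo scalars, as composition in the other color shows.

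Take a grid of nonzero value and cut the two edges at a black corner. This gives an operator $E$ with $\tr E\ne0$. If $E^\omega$ has rank one, insert it at the corner, which preserves the value. Otherwise $E$ is a multiple of one of finitely many invertible $E_0$, and we insert $E_0^{-1}(I\otimes I)$. This multiplies the value by $2/\tr E_0$.

Do this at every black corner of every original vertex. The grid falls apart into capped vertices and closed wires, one for each black face. The caps come from a finite set, and the matrices on the wires come from the finite group above. So the final value is a product of $O(n)$ fixed constants.
\end{proof}

\section{Square Roots}\label{sec:sqrt}

In this section, we assume that all arities are even, that~\eqref{eq:014} holds, and that some invertible available operator has infinite order. Define
\[
 R(t)=\langle1,t,t,t^2\rangle.
\]
By~\eqref{eq:fourier}, $R(t)^r=\frac12(1+t)^2R\bigl(\frac{1-t}{1+t}\bigr)$.

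\begin{lemma}\label{lem:R}
In a suitable basis, $R(t)$ is available in both colors for all $t$, and every member of $\Bin$ is a multiple of $I$ or $Z$.
\end{lemma}

\begin{proof}
Consider an irreducible family of available operators that contains the identity. By Lemma~\ref{lem:rigid}, $E(I)$, $E^*(I)$, and $E^r(I)$ are scalar for every member $E$. The first two conditions give $E=c\,I\otimes I+\sum J_{\sigma\tau}\,\sigma\otimes\tau$, with $\sigma,\tau\in\{X,Y,Z\}$. The third says that $J$ is symmetric. Thus $E$ is self-adjoint. Applying this to products shows that any two available one-parameter groups of the same color commute.

Now apply Lemma~\ref{lem:interp}. If $L$ is nilpotent, then its last nonzero power has a totally isotropic image in $\mathfrak{sl}_2$. That power is $\nu\otimes\nu$ with $\nu$ nilpotent, and it has a unary factor. So the group is $t^L$, and in some basis it is $\langle c(t)\rangle$ with $c_\sigma(t)=t^{a_\sigma}$. Normalize the exponents to have minimum 0, maximum $n$, and greatest common divisor~1. By~\eqref{eq:014}, the minimum and maximum each occur once.

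Let $t_0$ be a root of $\hat c_I(t)=\sum_\sigma t^{a_\sigma}$. By~\eqref{eq:014}, $\hat c(t_0)$ has only one nonzero entry. Hence every $t_0^{a_\sigma}$ is $\pm1$, which forces $t_0=-1$. So $\hat c_I(t)=(1+t)^n$, and setting $t=1$ gives $n=2$. The exponents are therefore $0,1,1,2$. The projection onto the lowest eigenspace is $\frac12\sigma\otimes\sigma$ for some $\sigma$. Composing with it in the other color translates the indices of $c$ by $\sigma$, and yields $R(t)$ after a change of basis.

Let $L$ now be the generator of $R$, and let $L'$ generate another such group. For all large $j$, the eigenvalues of $jL+L'$ are an affine image of $0,1,1,2$. Hence $L'$ is an affine function of $L$. Apply this to the conjugate of $R$ under left multiplication by a nonzero $\gamma\in\Bin$. We find that $\gamma I$ spans an extreme eigenspace of $R$, so $\gamma$ is a multiple of $I$ or $Z$.
\end{proof}

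\begin{lemma}\label{lem:square}
For every available operator $E$, the polynomial $\tr(ER(t))$ has the form $(\alpha+\beta t)^2$.
\end{lemma}

\begin{proof}
Assume that it is not zero. The family $(R(s)ER(t))^r(I)$ has nonzero trace generically, so it is scalar by Lemmas~\ref{lem:rigid} and~\ref{lem:R}. Decompose $E$ into nine blocks along $KI\oplus\Dg^\perp\oplus KZ$. They have distinct weights in $s$ and $t$, so $\sum_jx_jy_j$ is scalar for each block. Thus the off-diagonal blocks vanish, and the block on $\Dg^\perp$ is self-adjoint.

After a diagonal change of basis, either $E=\langle c\rangle$, or $E=\langle c\rangle+\nu\otimes\nu$ with $c_X=c_Y$ and $\nu\in\Dg^\perp$ nilpotent. In both cases the eigenvalues are the entries of $C=\left[\begin{smallmatrix}c_I&c_X\\c_Y&c_Z\end{smallmatrix}\right]$. Since $(\nu\otimes\nu)^r=\nu\otimes\nu$, both forms persist when we multiply by $R(t)$ or change color. Up to scalars and transposition, these operations replace $C$ by $gCg^\tp$, where $g$ is $\diag(1,t)$ or the Hadamard matrix. These matrices generate $\PGL_2(K)$. So by~\eqref{eq:014}, every matrix congruent to $C$ has 0, 1, or 4 nonzero entries.

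We have $\tr(ER(t))=(1,t)\,C\,(1,t)^\tp$. If this quadratic form were nondegenerate, we could choose a basis in which only the first vector is isotropic. In that basis, $C$ would have two or three nonzero entries.
\end{proof}

\subsection{The Spin Group}

Fix an arity $k=2m\ge4$. Identify $V^{\otimes k}$ with the exterior algebra of $K^k$ by recording the set of incoming arrows. On legs $j$ and $j+1$, the gate $t^{-1}R(t)$ is induced by the matrix
\[
 \frac1{2t}\begin{bmatrix}1+t^2&1-t^2\\1-t^2&1+t^2\end{bmatrix}
\]
on coordinates $j$ and $j+1$. It has determinant~1, so $R(t)$ is a matchgate signature in these coordinates. These matrices generate the special orthogonal group of $\sum_j(-1)^jx_j^2$. Hence $G=\mathrm{Spin}_k(K)$ acts on the available signatures of arity $k$. Let $r_j(\tau)$ be the one-parameter subgroup that acts as $\tau^{-2}R(\tau^2)$ on legs $j$ and $j+1$.

We use the standard model of the spin module. It has a basis $e_s$ with $s\in\{0,1\}^m$, one bit for each black corner. The subgroup at the $j$th black corner acts on bit $j$ as $\diag(\tau^{-1},\tau)$. The subgroup at the next white corner acts as $\tau^{\mp1}$ on the $\pm1$ eigenspaces of $X_jX_{j+1}$. The two half-spin modules are spanned by the $e_s$ of even and of odd weight. A spinor is \emph{pure} if it is a multiple of some $ge_s$. The pure spinors are exactly the matchgate signatures of arity $m$ (see~\cite{LMN13}).

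Put $c_s=Z^{s_1}\otimes\dots\otimes Z^{s_m}$. We write $\langle f',f\rangle$ for the value obtained by gluing two signatures along all legs.

\begin{lemma}\label{lem:root}
In a grid over $\Av$, let $g_1,\dots,g_n\in G$ act at $n$ vertices of arity $k$. Then the value is $\psi(g_1,\dots,g_n)^2$, where $\psi$ is a regular function that is, in each argument, a linear combination of matrix coefficients of the spin module.
\end{lemma}

\begin{proof}
Let $\varphi$ be the value, and assume $\varphi\ne0$. By Lemma~\ref{lem:square}, $\varphi$ has the form $(\alpha\tau^{-1}+\beta\tau)^2$ along every curve $g\,r_1(\tau)\,g'$ in one argument. The conjugates of the generator of $r_1$ span the Lie algebra of $G$. So at a generic point of any component of the zero set of $\varphi$, one of these curves is transverse. Every component therefore has even multiplicity.

The coordinate ring of a simply connected semisimple group is a unique factorization domain whose units are constants (see~\cite{KKLV89}). Hence $\varphi=\psi^2$. Along each curve, $\psi=\pm(\alpha\tau^{-1}+\beta\tau)$. Thus $r_1(\tau)$ has only the eigenvalues $\tau^{\pm1}$ on the module generated by $\psi$. The only irreducible modules with this property are the half-spin modules.
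\end{proof}

\begin{lemma}\label{lem:spinor}
Let $f\in\Av$ be nonzero of arity $k$. There is a nonzero vector $\ell$ in one half-spin module such that, for each $f'\in\Av$ of arity $k$, some linear form $\lambda$ satisfies
\[
 \langle f',gf\rangle=\lambda(g\ell)^2\qquad\text{for all }g\in G.
\]
The function $g\mapsto\langle c_s,gf\rangle$ is nonzero exactly when $s$ has the parity of $\ell$. If $\ell$ is pure, then $f$ is a matchgate signature.
\end{lemma}

\begin{proof}
Let $f'$ be such that $\langle f',gf\rangle$ is not identically zero. One exists by Corollary~\ref{cor:span}. By Lemma~\ref{lem:root}, $\langle f',gf\rangle=\tr(\Theta g)^2$, where $\Theta=\Theta^+\oplus\Theta^-$ acts on the two half-spin modules.

The black subgroups form a torus. A rescaled limit in this torus is the projection onto $c_s$ on signatures, and the projection onto $e_s$ on spinors. Inserting this limit between $h,g\in G$ gives
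\begin{equation}\label{eq:limit}
 2^{-m}\langle f',hc_s\rangle\,\langle c_s,gf\rangle=\bigl(e_s^\tp\,g\Theta h\,e_s\bigr)^2.
\end{equation}
So $e_s^\tp g\Theta he_s$ is a function of $g$ times a function of $h$, and each $\Theta^\pm$ has rank at most~1.

Suppose $\langle c_s,gf\rangle$ were nonzero as a function of $g$ for strings $s$ of both parities. The Weyl group is transitive on each parity class, so this would hold for all $s$. Capping the first $m-1$ black corners of a generic $gf$ would then give a member of $\Bin$ with nonzero components along both $I$ and $Z$, contrary to Lemma~\ref{lem:R}. Hence only one of $\Theta^\pm$ is nonzero, and $\Theta=\ell\otimes\lambda$. By~\eqref{eq:limit}, for $s$ of the parity of $\ell$, the function $\langle c_s,gf\rangle$ is a nonzero multiple of $(e_s^\tp g\ell)^2$. In particular, the line of $\ell$ does not depend on $f'$.

Suppose $\ell$ is pure. After translating $f$, assume $\ell=e_s$. A torus element $g$ multiplies $e_s$ by a scalar $\chi(g)$, and $\langle f',gf-\chi(g)^2f\rangle=0$ for every $f'\in\Av$. Corollary~\ref{cor:span} gives $gf=\chi(g)^2f$. This weight space is spanned by $c_s$. So the original $f$ is built from gates $R(t)$ and the binary signatures $I$ and $Z$, all of which are matchgate signatures.
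\end{proof}

\subsection{Reduction from a Squared \#CSP}

Take a plane graph with vertex set $U$, edge set $E$, and edge weights $t_e$. Turn each vertex into a black face and each edge into $R(t_e)$. The value of the resulting grid is
\begin{equation}\label{eq:ising}
 2^{|U|-|E|}\Bigl(\sum_{D\subseteq E\text{ with even degrees}}\ \prod_{e\in D}t_e\Bigr)^2.
\end{equation}
This is a form of the known relation between free fermions and two Ising models (cf.~\cite{Dub11}). To check it, expand $R(t)=\frac12\sum_{a,b\in\{0,1\}}t^{a+b}X^aY^b\otimes Y^bX^a$. Each black face takes a trace, which vanishes unless the $X$-lines and the $Y$-lines both have even degree there. Otherwise the trace is $\pm2$, with one sign for each crossing of an $X$-line and a $Y$-line. Two systems of closed curves in the plane cross an even number of times, so the signs cancel.

\begin{theorem}\label{thm:sqrt}
Under the assumptions of this section, $\PlHolant(\F)$ is in $\mathrm{FP}$.
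\end{theorem}

\begin{proof}
In arrow coordinates, an edge is a disequality, and $I$ and $Z$ are matchgate signatures. It suffices to show that every nonzero $f\in\Av$ of arity $k\ge4$ is a matchgate signature.

Suppose $f$ is not. If its spinor is odd, then capping all but one black corner of a generic translate shows that $Z\in\Bin$. So after translating $f$, and attaching $Z$ to one leg if necessary, we may assume that $\langle c_0,f\rangle\ne0$. Its spinor $\ell$ is then even, is not pure, and has $\ell(0,\dots,0)\ne0$. Regard $\ell$ as a signature of arity $m$. It is not a matchgate signature.

Take an instance of (H2) with $h=\ell$. Put $[1,0,t]$ on every edge, and let $W(t)$ be the value. Build a grid $\Omega_t$ by turning each parity vertex into a black face, each $[1,0,s]$ into $R(s)$, and each $\ell$ into $f$. We claim that
\begin{equation}\label{eq:ratio}
 \Holant_{\Omega_t}=\kappa\,W(t)^2,
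\end{equation}
where $\kappa\ne0$ does not depend on $t$.

Let $g_v$ act at each copy of $f$. By Lemmas~\ref{lem:root} and~\ref{lem:spinor}, the value is $\lambda(\bigotimes_vg_v\ell)^2$ for a linear form $\lambda$. Take the torus limit with $s=0$ at every copy. Up to a fixed nonzero factor, $\lambda(\bigotimes_vg_ve_0)^2$ is then the value of the grid in which each $f$ is replaced by $g_vc_0$.

That grid is built from $R$-gates, so~\eqref{eq:ising} applies. On the sum inside~\eqref{eq:ising}, a black gate $R(s)$ acts as $\diag(1,s)$. A white gate $R(s)^r$ adds an edge and acts as $(I+sX_jX_{j+1})/\sqrt2$, where $\sqrt2$ accounts for the power of two. With the normalization of $r_j$, this is the spin action. Hence the value is a fixed constant times $W_t(\bigotimes_vg_ve_0)^2$, where $W_t$ is the multilinear form defined by the instance of (H2). The tensors $\bigotimes_vg_ve_0$ form an irreducible set that spans the tensor product of the even half-spin modules. So $\lambda$ is, up to sign, a fixed multiple of $W_t$. This proves~\eqref{eq:ratio}.

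Since $R(2^j)=R(2)^j$, we can interpolate the polynomial $\Holant_{\Omega_t}$. The constant term $W(0)$ is a known nonzero power of $\ell(0,\dots,0)$. Taking a polynomial square root gives $W(t)$, and hence $W(1)$. This contradicts (H2).
\end{proof}

\section{Pinning Corners}\label{sec:ties}

In this section, we assume that $p_0$ is available at every corner. There are two settings. In the setting of Lemma~\ref{lem:odd}, we use the arrow basis and regard all corners as having one color. In the setting of Lemma~\ref{lem:rank23}, there are two colors. In both, states are arrows, charge is defined from these arrows, and $\bar y$ denotes the reversal of all arrows in $y$. All grids are connected.

At a corner of a grid, let $T_{\xi\eta}$ be the sum of the terms in which the two edges have states $\xi$ and $\eta$. We name the states so that $p_0$ means $\xi=\eta$. The diagonal operator with table $T$ is available at that color: cut both edges, and tie the two ends of each by $p_0$.

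Call a color \emph{soft} if $p_0+tp_1$ is available there for all $t$, and \emph{rigid} otherwise. We use the same words for corners.

\begin{lemma}\label{lem:corner}
If $T\ne0$, then its support is the diagonal, the antidiagonal, or everything. At a rigid corner, the ratios of its nonzero entries are roots of unity.
\end{lemma}

\begin{proof}
The indicator of the support is available by Lemma~\ref{lem:interp}. A support inside one row or column gives a unary factor. A support of size three has a partial trace with entries 2 and~1. Both contradict Lemma~\ref{lem:rigid}. If the support has size two, then a partial trace shows that the ratio is a root of unity. If the support is full and the operator has infinite order, then we get a diagonal group $t^L$. Its extreme projections must be $p_0$ and $p_1$, so the color is soft.
\end{proof}

\begin{lemma}\label{lem:tied}
Consider the grids obtained from $\F$-grids by inserting available ties at some corners, including all soft corners. These grids have few values.
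\end{lemma}

\begin{proof}
All entries lie in a fixed number field, so there are finitely many tables at rigid corners, up to scalars. Suppose the value is nonzero, and treat the untied corners in turn. If $T$ has support of size two, then the tie on that support is available, and inserting it preserves the value. Otherwise insert $p_0T_0^{-1}$, where $T_0$ is the fixed representative of the diagonal operator. This multiplies the value by a nonzero constant from a finite set.

In the end, only two terms $y$ and $\bar y$ survive. Each weight is a product of $O(n)$ fixed constants, and their ratio is a root of unity by Lemma~\ref{lem:rigid}.
\end{proof}

This settles the case in which no color is soft. From now on, assume that some color is soft. Then every diagonal member of $\Bin$ is a multiple of $I$ or $Z$. Indeed, $\diag(1,\zeta)$ and $p_0+2p_1$ give the interaction $[1,2\zeta,\zeta^2]$ between closed wires, and (H1) forces $\zeta^2=1$.

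\begin{lemma}\label{lem:onetie}
If $p_1$ is unavailable at some color, then $\PlHolant(\F)$ is low.
\end{lemma}

\begin{proof}
There are two colors in this case. Say $p_1$ is unavailable at white, so white is rigid. Tie all white corners of a grid by $p_0$. All edges around a white face then have the same state, and we obtain an instance of planar \#CSP whose variables are the white faces. Its constraints come from a finite set, namely the members of $\F$ with their white corners tied, in both colorings. Conversely, every connected planar instance over this set arises in this way. By Theorem~\ref{thm:CF}, the tied grid can be evaluated in polynomial time.

We claim that inserting $p_0$ at a white corner preserves a nonzero value. The support of $T$ is not the antidiagonal, and the claim is clear if it is the diagonal. Otherwise, suppose $T$ is a multiple of $\left[\begin{smallmatrix}1&x\\y&-1\end{smallmatrix}\right]$ with $x+y\ne0$. Both partial traces have nonzero trace, so they are scalar. This gives $1+x=y-1$ and $1+y=x-1$, which is impossible.

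By Lemma~\ref{lem:corner}, each insertion multiplies a nonzero value by a constant from a finite set. So the value of the tied grid yields a polynomial-size list containing the original value.
\end{proof}

\subsection{Arrow Reversal}

Assume now that both ties are available at every color. If $f\in\Av$ and $f(y)\ne0$, then ties reduce $f$ to its entries at $y$ and $\bar y$. Since there is no unary factor, $\chi_f(y)=f(\bar y)/f(y)$ is nonzero.

Tensor products and reversal show that the pairs $(\text{charge of }y,\ \chi_f(y))$ form a subgroup of $\mathbb{Z}\times K^*$. In particular, the charges form a group $d\mathbb{Z}$. If the charge is zero, then we can cap consecutive opposite arrows until two legs remain, so $\chi_f(y)=\pm1$. Hence $\chi_f(y)=\pm\lambda^{\text{charge}}$ for a fixed $\lambda$. We rescale the basis so that $\lambda=1$. This changes neither the ties nor the weights of terms.

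A \emph{pass} consists of $f\in\Av$, an input $y$, and an interval $J$ of legs bounded by two soft corners, such that $f(y)f(y^J)\ne0$. Here $y^J$ reverses the arrows in $J$. The \emph{flux} of the pass is the charge of $y$ on $J$, and its \emph{sign} is $\chi_f(y)\chi_f(y^J)$. We draw it with $J$ on top, so that it leads from a left corner to a right corner. The complementary interval gives the reverse pass, which has the same sign.

\begin{lemma}\label{lem:chain}
Consider a cyclic sequence of passes in which each ends at the color where the next begins. If the total flux lies in $d\mathbb{Z}$, then the product of the signs is~$1$.
\end{lemma}

\begin{proof}
Place the passes side by side. The total charges on top and on the bottom both lie in $d\mathbb{Z}$. On each side, add an available signature with an input of the opposite charge. Tie all top legs together and all bottom legs together, according to the chosen inputs. Then cap opposite arrows until two legs remain on each side.

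The result has four nonzero entries $M_{\xi\eta}$, where $\xi$ and $\eta$ record the reversal of the top and the bottom. The product of the signs is $M_{11}M_{01}/(M_{00}M_{10})$, since the added signatures contribute $\chi^2=1$ or cancel. Apply a weight $t$ at a side corner and cap the bottom. This gives $\diag(M_{00}+tM_{01},\,M_{11}+tM_{10})$, which is constant up to scalars by Lemma~\ref{lem:rigid}. The lemma follows.
\end{proof}

\subsection{Domain Walls}

Fix a term $y$ with $w(y)+w(\bar y)\ne0$, so that $w(\bar y)=w(y)$. Tie each rigid corner as it is in $y$. Describe every other term by the indicator $z$ of the edges on which it differs from $y$. Its \emph{wall} $D$ is the set of corners whose two edges have different values of $z$. The wall determines $z$ up to complementation. Put weights on the soft corners and apply Lemma~\ref{lem:rigid} to a partial trace of a corner table. This shows that complementary terms have equal weight. Let $w(D)$ be this weight divided by $w(y)$.

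The \emph{radial graph} has a node for each vertex and each face of the grid, and an edge for each corner. It is planar. Walls are its subgraphs that use only soft corners and have even degrees.

We have $w(D)=\prod_v\rho_v(z)$, where $\rho_v(0)=1$. We now modify the $\rho_v$ without changing this product. The passes at the vertices, taken at the input $y$, define a graph on the faces. The flux along a closed walk in this graph is an integer combination of the charges of the vertices. By Lemma~\ref{lem:chain}, the faces can be labeled $\pm1$ so that the sign of each pass is the product of the labels at its ends. For each corner in a face labeled $-1$, between consecutive legs $e$ and $e'$ at $v$, multiply $\rho_v$ by $i^{z_{e'}-z_e}$. These factors telescope around each face.

Now $\rho_v(\bar z)=\chi_{f_v}(y)\rho_v(z)$ whenever $z$ is constant at $v$ or is an interval between two soft corners. An even number of vertices have $\chi_{f_v}(y)=-1$. Choose an edge set that has odd degree exactly at those vertices, and multiply both ends of each of its edges $e$ by $(-1)^{z_e}$. After this, $\rho_v$ equals~1 when no wall meets $v$, and depends only on the two wall corners when exactly two do.

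Use these two-corner values in~\eqref{eq:pf} to put a matchgate signature at each vertex node of the radial graph. Put a parity signature at each face node, and delete the rigid corners. Let $\tilde w(D)$ be the resulting weight. This construction takes polynomial time.

\begin{lemma}\label{lem:walls}
For every wall $D$, we have $w(D)=\tilde w(D)$.
\end{lemma}

\begin{proof}
We first carry Lemma~\ref{lem:Q} over to walls. Consider an available operator on a left wire, a nonempty middle bundle, and a right wire, each with a chosen base state. Assume that it is diagonal on the outer wires, that the middle inputs are tied together, that the middle outputs are tied together, and that the corners on both sides of the bundle are soft. Its entries are $g(l,m,m',r)$, where the four bits record reversal of the left wire, the middle inputs, the middle outputs, and the right wire. Call it a \emph{wall coupler} if, for some power $\varepsilon$ of $i$, the function $\varepsilon^{m-m'}g$ is invariant under complementing all four bits. That function is then an even matrix in the variables
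\[
 a=l\oplus m,\qquad b=m\oplus r,\qquad a'=l\oplus m',\qquad b'=m'\oplus r.
\]

Operations (C1)--(C3) apply to wall couplers, with weights placed at the soft corners. Operation (C4) applies when the adjacent corners have the same color: close the two adjacent wires into a loop, and tie the two middle bundles together above and below it. The factors $\varepsilon$ multiply, and the formulas for $T$ and $T'$ are unchanged. At each soft color, $p_0+2p_1$ with a cap and a cup as its middle bundle is a wall coupler. It has $Q=0$ and the table $\left[\begin{smallmatrix}1&2\\2&1\end{smallmatrix}\right]$.

Lemma~\ref{lem:diagonal} also holds. In its reduction, the middle bundle of $g\circ g^\pi$ has charge zero, so within each face we can tie all bundles together and cap them off. Since $g$ is diagonal, all bundles in the grid then carry the same bit. The grid has twice the value of the connected instance of (H1). The proof of Lemma~\ref{lem:Q} now shows that $Q(g)=0$ for every wall coupler with a nonzero table.

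We repeat the induction of Lemma~\ref{lem:wick} on the radial graph, over the given grid and its iterated double covers. The modifications of the $\rho_v$ lift to these covers. A wall has no bridge. If it has degree at most~2 at every vertex node, then the claim holds by construction. Otherwise choose consecutive wall corners $a,b$ at a vertex $v$ that do not form an edge cut of $D$.

Tie all corners outside $D$, and put weights $t$ on $D-\{a,b\}$. Cut the edges of $v$ between $a$ and $b$, to form the middle bundle. Also cut the edge just before $a$ and the edge just after $b$, and tie the two ends of each. We claim that this gives a wall coupler for generic $t$. The entries with $m=m'$ are invariant under complementation, because complementary terms have equal weight. Each nonzero entry with $(m,m')=(1,0)$ arises from the base entry by a pass from a left corner to a right corner. These passes all have the same flux, since each outer wire contributes charge zero. Lemma~\ref{lem:chain}, applied to one of them and the reverse of another, shows that they have a common sign. We take $\varepsilon^2$ to be this sign.

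Hence~\eqref{eq:Q} holds. The factors $\varepsilon$ cancel in each of its products. Its right side consists of wall weights in the double cover branched at one point on each of the two outer edges. At a branch point, the cover has a tie, which meets no wall. The radial graph lifts to this cover, and $a,b$ are the only edges of $D$ that change sheets. The rest of the induction is as in Lemma~\ref{lem:wick}.
\end{proof}

\begin{theorem}\label{thm:ties}
If $p_0$ is available at every corner, then $\PlHolant(\F)$ is low.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:tied} and~\ref{lem:onetie}, we may assume that some color is soft and that both ties are available everywhere. Let $r$ assign ties to the rigid corners and $s$ to the soft corners. Let $W(r,s)$ be the value of the tied grid. It is a sum of at most two terms, and $\Holant_\Omega=\sum_{r,s}W(r,s)$.

We claim that $W(r,s)=\alpha(r)\beta(s)$ for some $\alpha$ and $\beta$. Otherwise, choose two nonzero and nonproportional rows $r,r'$ at least Hamming distance. Tie the rigid corners on which they agree. By minimality, no other nonzero row survives. Put integer weights $t$ on the soft corners, and consider a corner on which $r$ and $r'$ differ. By Lemma~\ref{lem:corner}, the ratio of $\sum_st^sW(r,s)$ to $\sum_st^sW(r',s)$ takes finitely many values. So these two polynomials are proportional, a contradiction.

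Given a pair with $W(r,s)\ne0$, Lemma~\ref{lem:walls} and Section~\ref{sec:matchgates} let us compute $\sum_{s'}W(r,s')$ in polynomial time. They also let us test whether $s$ is the lexicographically first nonzero position in its row. This position $s_*$ is the same in every nonzero row.

Let $W_*$ be the sum of $W(r,s)$ over the pairs that pass the test, possibly with some bits of $r$ and $s$ prescribed. It is either zero or the value of a grid with all soft corners tied. By Lemmas~\ref{lem:tied} and~\ref{lem:list}, it is low. If the unrestricted sum $W_*$ is zero, then $\Holant_\Omega=0$. Otherwise, fix bits one at a time while keeping the sum nonzero. This finds a pair with $W(r,s_*)\ne0$, and
\[
 \Holant_\Omega=\frac{W_*}{W(r,s_*)}\sum_sW(r,s).\qedhere
\]
\end{proof}

\section{Main Dichotomy}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
As in Section~\ref{sec:span}, we may assume that $\F$ is balanced. Suppose $\PlHolant(\F)$ is not $\SP$-hard. We show that it is low.

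If there is a pin, apply Theorem~\ref{thm:pins}. Assume there is none. If a nonzero signature of odd arity is available, apply Lemma~\ref{lem:odd} and Theorem~\ref{thm:ties}. Assume that all arities are even. If~\eqref{eq:014} fails, apply Lemma~\ref{lem:rank23} and Theorem~\ref{thm:ties}. If~\eqref{eq:014} holds, then either every invertible available operator of arity~4 has finite order and Lemma~\ref{lem:finite} applies, or Theorem~\ref{thm:sqrt} applies. This covers all cases.

Finally, suppose a problem is both $\SP$-hard and in $\mathrm{FP}^A$ with $A\in\WPP$. Then $\PP\subseteq\mathrm{P}^A$, so $\PP^{\PP}\subseteq\PP^A=\PP$, and the counting hierarchy equals $\PP$.
\end{proof}

\end{document}
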